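# Orlov's conjecture on Rouquier dimension in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov conjectured that the Rouquier dimension of the derived category of a smooth quasi-projective variety equals the dimension of the variety. We prove this for all varieties in any bounded family, over all fields of sufficiently large characteristic. In particular, every smooth quasi-projective variety over a number field satisfies the conjecture modulo all but finitely many primes.

## 1. Introduction

The New Intersection Theorem says that over a local ring of dimension $n$, a finite free complex with nonzero homology of finite length has length at least $n$. Bridgeland and Iyengar [BI] treated the extreme case for rings containing a field: if the length is $n$ and the residue field is a summand of $H_0$, then the ring is regular. At a smooth point it takes exactly $n$ mapping cones to build the residue field from free modules. Orlov conjectured that this local count governs the whole derived category of a smooth variety.

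Write $D^b(X)$ for the bounded derived category of coherent sheaves. For $G\in D^b(X)$, let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_{m+1}$ consist of the summands of cones of maps from $\langle G\rangle_1$ to $\langle G\rangle_m$. The *Rouquier dimension* $\operatorname{Rdim}X$ is the least $m$ such that $D^b(X)=\langle G\rangle_{m+1}$ for some $G$.

**Conjecture** (Orlov [Or, Conjecture 10]). If $X$ is smooth and quasi-projective over a field, then $\operatorname{Rdim}X=\dim X$.

**Previous results.** Rouquier [Ro, §7] proved that $\operatorname{Rdim}X\ge\dim X$ for every reduced separated scheme of finite type over a field. He also proved that $\operatorname{Rdim}X\le2\dim X$ in the smooth quasi-projective case. The conjecture is known for several special classes, including:

- affine varieties, projective spaces and quadrics [Ro], and quasi-affine varieties [Ol];
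- curves [Or];
- del Pezzo surfaces [BF], some blow-ups of projective spaces [Pi], and some varieties of Fermat type [BFK];
- some examples coming from mirror symmetry [BC], and toric varieties [FH, HHL].

Olander [Ol] showed that $\dim X$ cones always suffice if infinitely many generators are allowed. The difficulty is to find a single generator.

**Theorem A.** *Let $S$ be a scheme of finite type over $\mathbb Z$, and let $\mathcal X\to S$ be smooth and quasi-projective of relative dimension $n$. There is an integer $p_0$ such that*
$$\operatorname{Rdim}\mathcal X_s=n$$
*for every field $K$ of characteristic $p>p_0$ and every $s\in S(K)$ with $\mathcal X_s\neq\emptyset$.*

Smooth projective varieties of given dimension and bounded degree form a bounded family over $\mathbb Z$. Hence:

**Corollary.** *For all $n$ and $d$ there is an integer $p_0(n,d)$ such that Orlov's conjecture holds for every smooth, geometrically connected, projective variety of dimension $n$ and degree at most $d$ over a field of characteristic $p>p_0(n,d)$.*

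There is no restriction on the geometry. The corollary covers K3 surfaces, abelian varieties, Calabi–Yau varieties and varieties of general type. For one class of varieties we also give a short proof that works in every positive characteristic and allows singularities.

**Theorem B.** *If $X$ is a globally $F$-regular projective variety over an algebraically closed field of characteristic $p>0$, then $\operatorname{Rdim}X=\dim X$.*

Our generators are built from Frobenius pushforwards and depend on $p$. We do not prove the conjecture in characteristic zero, nor for arbitrary varieties in small characteristic.

**Method.** We must show that a composite $f$ of $n+1$ ghost maps is zero (§2). The Frobenius pullback of any complex carries a connection, so its twisted cohomology is a module over a homogenized Weyl algebra, with $2n$ operators $x_i,\partial_i$. We tensor with one fixed connection $\mathcal E$, which carries $n$ further operators and an action of $k[y]/(y^p)$. A Koszul complex on these $3n$ operators kills any composite of $3n+1$ ghosts.

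The missing $2n$ ghosts come from arithmetic: the obstruction $o$ to lifting modulo $p^2$ is always a composite of two ghosts. So $o^nf$ is killed. We choose $\mathcal E$ so far from liftable that $f$ can be recovered from $o^nf$.

Frobenius pushforwards were studied as generators in [BILMP]. We use the inverse Cartier transform of Ogus and Vologodsky [OV], which builds on [DI]. The computation in Step 1 of §4 is modelled on the divided power obstruction in [BO, §3].

## 2. Ghosts, and the proof of Theorem B

A morphism $f$ is a *$G$-ghost* if $\operatorname{Hom}(G[i],f)=0$ for all $i$. The next lemma is standard; see [Ch].

**Lemma 2.1.**

(a) *Let $X$ be smooth and projective over a field. If every composite of $m$ $G$-ghosts in $D^b(X)$ is zero, then $D^b(X)=\langle G\rangle_m$.*

(b) *Let $C_0\to\dots\to C_m$ be morphisms in a filtered derived category, where the filtrations have graded pieces indexed by $0,\dots,m-1$. If each morphism is zero on each graded piece, then the composite is zero in the underlying derived category.*

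*Proof.* (a) Given $A_0$, let $A_{i+1}$ be the cone of $\bigoplus_j\operatorname{Hom}(G[j],A_i)\otimes G[j]\to A_i$. Each map $A_i\to A_{i+1}$ is a ghost. The fibre of $A_0\to A_m$ lies in $\langle G\rangle_m$. Since this map is zero, $A_0$ is a summand of its fibre.

(b) The first morphism factors through $\operatorname{Fil}^1C_1$, which has $m-1$ graded pieces. Use induction. ∎

*Proof of Theorem B.* Global $F$-regularity means that for every effective Cartier divisor $H$, the map $\mathcal O_X\to F^e_*\mathcal O_X(H)$ splits for some $e>0$. It implies that $X$ is Cohen–Macaulay [Sm]. A general projection $\pi\colon X\to\mathbb P^n$, where $n=\dim X$, is therefore finite, flat and generically étale.

Consider the generic separability idempotent of $\pi_*\mathcal O_X\otimes\pi_*\mathcal O_X$. Clear its denominators with a nonzero form $\gamma$ on $\mathbb P^n$, and put $H=\pi^*\operatorname{div}\gamma$. For every $\mathcal O_X$-module $M$, the map $\gamma\colon M\to M(H)$ then factors naturally through $(\pi^*\pi_*M)(H)$.

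Choose $e$ for this $H$, and let $A\in D^b(X)$. The map $A\to F^e_*((LF^{e*}A)(H))$ splits. Hence $\mathrm{id}_A$ factors through $F^e_*((\pi^*N)(H))$, where $N=\pi_*LF^{e*}A$.

The functor $N\mapsto F^e_*((\pi^*N)(H))$ is exact and $A$ is bounded, so we may replace $N$ by a bounded truncation. By Beilinson's resolution, $N\in\langle\bigoplus_{i=0}^n\mathcal O(i)\rangle_{n+1}$. Thus $\operatorname{Rdim}X\le n$, and Rouquier's lower bound gives equality. ∎

## 3. Two algebraic tools

From now on $k$ is algebraically closed of characteristic $p$, and $W=W(k)$.

### The obstruction operator

Let $\tilde{\mathcal A}$ be a flat $W$-algebra, possibly graded or a sheaf of algebras, and put $\mathcal A=\tilde{\mathcal A}/p$. Every complex $M$ of $\mathcal A$-modules sits in a triangle
$$M[1]\to k\otimes^L_WM\to M\xrightarrow{\ o\ }M[2].$$
The map $o$ is Eisenbud's operator [Ei] for the element $p$. It has the following properties.

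- **(o1)** It is a natural transformation of triangulated functors.
- **(o2)** It commutes with reductions of derived functors defined over $W$. We use this for restriction to open sets, $R\Gamma$, and tensor products.
- **(o3)** It vanishes on any complex of the form $k\otimes_W^L\tilde M$.
- **(o4)** Let $M$ be a bounded above free complex, and lift its differential to $\tilde d$ with $\tilde d^2=pt$. Then $o=\pm t$.

To see (o1) and (o2), replace $k$ by the Koszul DG algebra $W[\varepsilon]$ with $d\varepsilon=p$. The triangle comes from the sequence $0\to M[1]\to W[\varepsilon]\otimes_WM\to M\to0$, which every $W$-linear DG functor preserves. In (o3), the map $k\otimes^L_WM\to M$ has a section. For (o4), compute $k\otimes_W^LM$ using the free resolution $\tilde M\oplus\tilde M[1]$ with differential $\left(\begin{smallmatrix}\tilde d&p\\-t&-\tilde d\end{smallmatrix}\right)$.

All rings below that are defined by equations over $\mathbb Z$ are given their evident lifts to $W$.

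### Modules over $L=k[y]/(y^p)$

Let $M$ be a bounded complex of $L$-modules, or of sheaves with an $L$-action. For $1\le a<p$, let $\hat C_a(M)$ be the total complex of the doubly infinite periodic complex
$$\cdots\to M\xrightarrow{y^a}M\xrightarrow{y^{p-a}}M\to\cdots,$$
where $y^a$ leaves the even positions. Put $\hat C=\hat C_1$. Call a morphism in $D^b(\operatorname{Mod}L)$ *stably zero* if it factors through a bounded complex of free modules.

**Lemma 3.1.**

(a) *Each $M\in D^b(\operatorname{Mod}L)$ receives a map $I[-s]\to M$ whose cone is a bounded free complex, where $I$ is a direct sum of cyclic modules.*

(b) *If $H^0\hat C_a(\alpha)=0$ for all $a$, then $\alpha$ is stably zero.*

(c) *If $\alpha$ is stably zero and $\mathcal G$ is a sheaf with an $L$-action, then $\hat C(\mathcal G\otimes_k\alpha)=0$ in the derived category. Here $y$ acts as $y\otimes1+1\otimes y$.*

*Proof.* Injective $L$-modules are free, and every $L$-module is a direct sum of cyclic modules. Truncating an injective resolution gives (a).

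The quotient of $D^b(\operatorname{Mod}L)$ by the bounded free complexes is the stable module category [Ri]. There $H^0\hat C_a$ is the functor $\operatorname{Hom}(L/y^a,-)$, and every object is a sum of modules $L/y^a$. This gives (b).

For (c), note that $\mathcal G\otimes_kL$ is free over $L$, so $\hat C(\mathcal G\otimes_kL)$ is exact. ∎

## 4. A module that is far from liftable

Fix $n\ge1$, and put $V=k^n$ and $GL=GL(V)$. A *Higgs module* is a finite-dimensional $GL$-equivariant $\operatorname{Sym}V$-module. Write $\theta_1,\dots,\theta_n$ for the action of the standard basis of $V$. On a Hom space between two modules, these and all other operators act by commutators.

Let $\operatorname{Kos}_\theta(H)=H\otimes\bigwedge^\bullet V^*$ be the cohomological Koszul complex. Let $\omega=\bigwedge^nV$, with $\theta=0$. Then $H^n\operatorname{Kos}_\theta(\omega)=k$.

Our modules will depend on $p$. We say that they have *bounded weights* if their torus weights lie in a finite set depending only on $n$. Their dimensions may grow with $p$. For large $p$ such modules are semisimple over $GL$, because a fixed determinant twist makes them polynomial of degree less than $p$.

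Put $\Lambda=L[w_1,\dots,w_n]$. For $\Lambda$-modules $M$ and $M'$, define
$$\langle M,M'\rangle=\hat C\big(\operatorname{Kos}_{w}\operatorname{Hom}_k(M,M')\big).$$
This is exact in $M'$ and extends to bounded complexes $M'$. We use the same notation for sheaves, with $\mathcal Hom_{\mathcal O}$ in place of $\operatorname{Hom}_k$.

**Proposition 4.1.** *For $p$ large in terms of $n$, there is a Higgs module $E$ with bounded weights and a commuting $\Lambda$-action, with the following properties.*

(i) *$E$ has a grading, preserved by $GL$ and the $\theta_i$, in which $y$ has degree one.*

(ii) *Let $\epsilon\in H^{2n}\operatorname{Kos}_\theta\langle E,E\rangle$ be the image of the class of $\mathrm{id}_E$ under $o^n\colon E\to E[2n]$, where $o$ is formed over $\operatorname{Sym}V\otimes\Lambda$. There is a diagram of complexes of Higgs modules with bounded weights*
$$\phi\colon\quad\langle E,E\rangle[2n]\xleftarrow{\ \simeq\ }H'\longrightarrow\omega[n]$$
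*such that $\phi(\epsilon)\ne0$ in $H^n\operatorname{Kos}_\theta(\omega)=k$.*

*Proof.* Put $r=4n^2$, $q=\lfloor p/r\rfloor$ and $h=(p-1)/2$. Define
$$R=k[w]/(w_1^{rq},\dots,w_n^{rq}),\qquad g=(w_1\cdots w_n)^q,$$
$$\ell=y+w_1+\dots+w_n,\qquad N=R[y]/(\ell^h).$$
Since $\ell^p=y^p$ in $R[y]$, the module $N$ is a module over $R\otimes L=R[\ell]/(\ell^p)$. It is free over $R$.

**Step 1: $g^no^n\neq0$ in $\operatorname{Ext}^{2n}_{R\otimes L}(N,N)$.**

The module $N$ has a periodic free resolution with differentials $\ell^h$ and $\ell^{p-h}$. Both act as zero on $N$, so the Ext group is $N$. In $W[w,y]/(w_i^{rq},y^p)$, the product of the two differentials is $p\delta$, where
$$\delta=\Big(\ell^p-y^p-\sum w_i^p\Big)\Big/p\in\mathbb Z[w,y].$$
By (o4), $o^n$ corresponds to $\pm\delta^n\in N$.

In the torsion-free ring $\mathbb Z[w,\ell]/(w_i^{rq},\ell^h)$ we have $\delta=-y^p/p$. Therefore
$$\delta^n=\pm p^{-n}(\ell-w_1-\dots-w_n)^{np}.$$
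A surviving monomial $\ell^{a_0}w_1^{a_1}\cdots w_n^{a_n}$ of degree $np$ has coefficient $\pm(np)!/(p^n\prod a_i!)$. This is prime to $p$, because $n<p$ and all $a_i<p$.

So it suffices to find a monomial of degree $np$ with $a_0<h$ and $a_i<(r-n)q$ for $i\ge1$. One exists for large $p$, since
$$h-1+n\big((r-n)q-1\big)\ \ge\ np+\tfrac p4-nr-n-2 .$$

**Step 2: a diagram of quotients of $R$.**

Let $\Pi=\{1,\dots,r\}^n$. A *diagram* is a family $(M_{\mathbf a})_{\mathbf a\in\Pi}$ of $k[w]$-modules with commuting maps $M_{\mathbf a}\to M_{\mathbf a-e_i}$. Let $R_\bullet$ be the diagram $R_{\mathbf a}=k[w]/(w_i^{qa_i})$ with the natural surjections. We claim that, in the category of diagrams,
$$\operatorname{End}(R_\bullet)=R,\qquad g\operatorname{Ext}^{j}(R_\bullet,R_\bullet)=0\ \ (j>0),\qquad\operatorname{Ext}^{j}(R_\bullet,R_\bullet)=0\ \ (j>n).\tag{1}$$

By the Künneth formula it suffices to treat one variable, with $g=w^q$. Then $R_\bullet$ is the quotient of the constant diagram $k[w]$, which is projective, by the diagram $I_a=(g^a)$. The map $R=\operatorname{Hom}(k[w],R_\bullet)\to\operatorname{Hom}(I_\bullet,R_\bullet)$ is zero. The complex $\operatorname{RHom}(I_\bullet,R_\bullet)$ is
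$$\bigoplus_{a\le r}R_a\longrightarrow\bigoplus_{a<r}R_a,\qquad(b_a)\mapsto(b_{a+1}-gb_a).$$
This map is surjective. By induction on $a$, an element of its kernel has $b_a\in g^{a-1}R_a$, and so is killed by $g$. This proves (1).

**Step 3: from diagrams to equivariant modules.**

For $\mathbf a\in\Pi$, let $\lambda(\mathbf a)$ be the partition with parts $r(n+1-i)-a_i$. These are exactly the partitions between $\lambda^-=\lambda(r,\dots,r)$ and $\lambda^+=\lambda(1,\dots,1)$. When one of them contains another, the difference is a horizontal strip.

Let $\mathcal C$ be the category of equivariant $(\operatorname{Sym}V)[w]$-modules that are polynomial representations of degree at most $|\lambda^+|$. For large $p$ it has projective generators $P_\mu$, obtained by truncating $\mathbb S_\mu V\otimes(\operatorname{Sym}V)[w]$ above degree $|\lambda^+|$. Here $\mathbb S_\mu$ is the Schur functor. By Pieri's rule, $\operatorname{Hom}(P_\nu,P_\mu)$ is free of rank one over $k[w]$ if $\nu/\mu$ is a horizontal strip, and is zero otherwise.

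We use the following fact in characteristic zero, which goes back to Olver [SS, Proposition 1.3.3]: *the submodule of $\mathbb S_\lambda V\otimes\operatorname{Sym}V$ generated by a constituent $\mathbb S_\mu V$ contains every constituent $\mathbb S_\nu V$ with $\nu\supseteq\mu$.*

It follows that the generators of the Hom modules among the $P_{\lambda(\mathbf a)}$ compose to generators. This involves finitely many scalars, so it remains true over $W$ and $k$ for large $p$. Normalize these generators to be compatible with fixed generators $P_{\lambda(\mathbf a)}\to P_{\lambda^-}$. Then
$$\operatorname{mult}(H)_{\mathbf a}=\operatorname{Hom}(P_{\lambda(\mathbf a)},H)$$
defines an exact functor from $\mathcal C$ to diagrams.

In the other direction, $\bigoplus_{\mathbf a}\mathbb S_{\lambda(\mathbf a)}V$ is a quotient module of $\mathbb S_{\lambda^-}V\otimes\operatorname{Sym}V$. Tensoring its structure maps with those of a diagram $M$ gives an object
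$$\Sigma M=\bigoplus_{\mathbf a}\mathbb S_{\lambda(\mathbf a)}V\otimes M_{\mathbf a}\in\mathcal C,\qquad\operatorname{mult}\Sigma M=M.$$
The functor $\Sigma$ is defined over $W$. We claim that there are $k[w]$-linear isomorphisms
$$\operatorname{Ext}^*(M,M')\cong\operatorname{Ext}^*_{\mathcal C}(\Sigma M,\Sigma M')\cong H^*\big(\operatorname{Kos}_{\theta,w}\operatorname{Hom}_k(\Sigma M,\Sigma M')\big)^{GL}.\tag{2}$$

The second comes from the truncated Koszul resolution of $\Sigma M$. For the first, resolve $\Sigma M$ by sums of modules $P_\mu$ with $\mu\supseteq\lambda^-$. There are two cases.

- If $\mu=\lambda(\mathbf a)$, then $\operatorname{mult}P_\mu$ is the projective diagram at $\mathbf a$, and $\operatorname{Hom}(P_\mu,\Sigma M')=M'_{\mathbf a}$.
- Otherwise $\mu\not\subseteq\lambda^+$, so $\operatorname{mult}P_\mu=0$ and $\operatorname{Hom}(P_\mu,\Sigma M')=0$.

Thus $\operatorname{mult}$ gives a projective resolution of $M$ with the same Hom complex. This proves (2).

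**Step 4: the module $E$.**

Put $\mathbb E=\Sigma R_\bullet$ and $E=\mathbb E\otimes_RN$. The degree in $w$ and $y$ gives the grading in (i).

Consider the complex of $R$-bimodules $Q=(\operatorname{Kos}_{\theta,w}\operatorname{End}_k\mathbb E)^{GL}$. By (1) and (2), the cone of the natural map $R\to Q$ has cohomology only in degrees $1,\dots,n$, and $g$ kills this cohomology. By Lemma 2.1(b), $g^n$ kills the cone in $D^b(R\otimes R)$. So there is a morphism $Q\to R$ in that category such that the composite $R\to Q\to R$ is $g^n$.

Let $N'$ be a bounded complex of $R\otimes L$-modules that are finite and free over $R$. Writing $N^\vee=\operatorname{Hom}_R(N,R)$, we have
$$\big(\operatorname{Kos}_\theta\langle E,\mathbb E\otimes_RN'\rangle\big)^{GL}=\hat C\big(Q\otimes_{R\otimes R}(N^\vee\otimes_kN')\big).$$
The right side is exact in $Q$. With $R$ in place of $Q$, it becomes $\hat C\operatorname{Hom}_R(N,N')$. For $N'=N$, its cohomology in degree $2n$ is $\operatorname{Ext}^{2n}_{R\otimes L}(N,N)$, by the periodic bimodule resolution of $L$.

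The morphism $o^n\colon N\to N[2n]$ is represented by a roof of such complexes $N'$, obtained by truncating the periodic resolution. By (o2), the map $R\to Q$ therefore sends the class $o^n$ to $\epsilon$. The map $Q\to R$ then sends $\epsilon$ to $g^no^n$, which is nonzero by Step 1. So $\epsilon$ is a nonzero class in the invariant subcomplex. That subcomplex is a direct summand of $\operatorname{Kos}_\theta\langle E,E\rangle$.

**Step 5: the map $\phi$.**

Put $H=\langle E,E\rangle[2n]$, and take its Koszul resolution $\operatorname{Sym}V\otimes\bigwedge^\bullet V\otimes H$. Choose $d_1$, independent of $p$, larger than all weights of the centre of $GL$ on $\bigwedge^\bullet V\otimes H$. Let $H'$ be the quotient of the resolution by its part of central weight greater than $d_1$.

Then $H'$ has bounded weights, and $H'\to H$ is a quasi-isomorphism. Moreover $H'/VH'$ still computes $k\otimes^L_{\operatorname{Sym}V}H$. Hence projection to the top Koszul degree is a quasi-isomorphism
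$$\operatorname{Kos}_\theta H'\to(H'/VH')\otimes\omega^{-1}[-n].$$
The image of $\epsilon$ is a nonzero invariant class. By semisimplicity, some equivariant chain map from the target to $k$ is nonzero on it. This gives the required map $H'\to H'/VH'\to\omega[n]$. ∎

## 5. Connections with bounded poles

### Spreading out

To prove Theorem A we need only the upper bound, and we may assume $n\ge1$. By Noetherian induction we may assume that $S$ is integral, and we may replace it by a nonempty open subset. If its generic point has positive characteristic, take $p_0$ to be that characteristic. Otherwise we may assume that $S$ is smooth over $\mathbb Z$.

In the generic fibre of $\mathcal X$, choose a dense affine open set $U$ with an étale map $(x_1,\dots,x_n)\colon U\to\mathbb A^n$. Let $\partial_1,\dots,\partial_n$ be the dual vector fields. By Hironaka's theorems, the generic fibre has a smooth projective compactification $\bar X$. There is also a sequence of blow-ups in smooth centres $Y\to\bar X$, isomorphic over $U$, such that $D=Y\setminus U$ is a simple normal crossings divisor.

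Spread these data out over $S$. On each fibre, pushforward and restriction give essentially surjective functors
$$D^b(Y_s)\to D^b(\bar X_s)\to D^b(\mathcal X_s).$$
So it suffices to treat the fibres of $Y$.

A *connection* will mean a quasi-coherent sheaf with an integrable logarithmic connection. It lives either on $(Y,D)$ or on $(Y\times Y,\mathbb D)$, where $\mathbb D=D\times Y+Y\times D$.

Choose $c\geq1$ such that each $x_i$ is a section of $\mathcal O(cD)$ and each $\partial_i$ is a section of $T_Y(-\log D)(cD)$. Write $\mathcal N\{j\}$ for $\mathcal N(jcD)$ on $Y$, and for $\mathcal N(jc\mathbb D)$ on $Y\times Y$. Let $z\colon\mathcal N\{j\}\to\mathcal N\{j+1\}$ be the canonical map.

On $Y$, the operators $z,x_i,\partial_i$ map $\mathcal N\{j\}$ to $\mathcal N\{j+1\}$. They commute, except that
$$\partial_ix_i-x_i\partial_i=z^2.\tag{3}$$
On $Y\times Y$ we obtain $2n$ commuting operators $\mathcal N\{j\}\to\mathcal N\{j+1\}$:
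$$u_i=x_i\otimes z-z\otimes x_i,\qquad v_i=\partial_i\otimes z+z\otimes\partial_i .$$

Let $\Delta$ be the diagonal, and let $Z$ be the closure of $U\times_{\mathbb A^n}U$ in $Y\times Y$. Let $\mathcal K$ be the Koszul complex on $u_1,\dots,u_n$, with a sum of copies of $\mathcal O\{-a\}$ in degree $-a$. Put $\mathcal Q=\ker(\mathcal K\to\mathcal O_Z)$.

Over $U\times U$, the complex $\mathcal Q$ is exact, $\Delta$ is open and closed in $Z$, and the $v_i$ are tangent to both. So on the generic fibre there are integers $e\geq0$ and $j_1$ with the following properties.

- **(G1)** The map $z^e$ is zero on the cohomology sheaves of $\mathcal Q$.
- **(G2)** The $v_i$ act on the twists of $\mathcal O_Z$ and $\mathcal O_\Delta$. The map $z^e\colon\mathcal O_\Delta\{-e\}\to\mathcal O_\Delta$ lifts to a map $\mathcal O_\Delta\{-e\}\to\mathcal O_Z$ commuting with the $v_i$.
- **(G3)** $\mathcal O_Y\{2(j_1+n)\}\,dx_1\wedge\dots\wedge dx_n\subseteq\Omega^n_Y$.

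By generic flatness, after shrinking $S$ these statements hold on every fibre. Put $j_0=j_1-(n+2)e$. **The integers $c,e,j_0,j_1$ do not depend on $p$.** We choose $p_0$ large enough for §4, and so that $p>p_0$ implies
$$p\ge-2cj_0.\tag{4}$$

From now on $Y,D,U$ denote the fibres at a point of $S(k)$, with $p>p_0$. Since $S$ is smooth over $\mathbb Z$, the point lifts to $S(W)$. Fix a lift. This lifts all the data above to $W$.

Let $F\colon Y\to Y'$ be the relative Frobenius, and let $D'\subset Y'$ be the twist of $D$. All our differential operators are linear over $p$th powers.

### Two Koszul complexes

For a connection $\mathcal N$ on $Y$, let $\mathrm{DR}_j(\mathcal N)$ be the Koszul complex on $z\partial_1,\dots,z\partial_n$, with terms
$$F_*\mathcal N\{2(j+b)\}\otimes\textstyle\bigwedge^bk^n\qquad(0\le b\le n).$$
It is a complex of $\mathcal O_{Y'}$-modules. Over $U$ it is the de Rham complex.

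For a connection $\mathcal N$ on $Y\times Y$, let $\mathrm K_j(\mathcal N)$ be the Koszul complex on the $u_i$ and $v_i$. We place it in degrees $b=-n,\dots,n$, with terms
$$(F\times F)_*\mathcal N\{j+b\}\otimes\textstyle\bigwedge^{n+b}k^{2n}.$$
Both constructions extend to complexes by totalization. The augmentation $\mathcal K\to\mathcal O_\Delta$ gives a natural map
$$\rho\colon\mathrm K_j(\mathcal N)\to\Delta_*\mathrm{DR}_j(\Delta^*\mathcal N).$$

**Lemma 5.1.** *Let $\mathcal N$ be a complex of locally free connections on $Y\times Y$. In the derived category of $Y'\times Y'$, the inclusion*
$$\Delta_*\mathrm{DR}_{j_0}(\Delta^*\mathcal N)\to\Delta_*\mathrm{DR}_{j_1}(\Delta^*\mathcal N)$$
*factors through $\rho$.*

*Proof.* For a complex $\mathcal F$ on whose twists the $v_i$ act, let $[\mathcal F]_j$ be the Frobenius pushforward of the Koszul complex on the $v_i$ starting with $\mathcal F\otimes\mathcal N\{j\}$. This is exact in $\mathcal F$. We have
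$$[\mathcal K]_j=\mathrm K_j(\mathcal N),\qquad[\mathcal O_\Delta]_j=\Delta_*\mathrm{DR}_j(\Delta^*\mathcal N).$$

The canonical filtration of $\mathcal Q$ has $n+1$ graded pieces and is preserved by the $v_i$. By (G1) and Lemma 2.1(b), the map $[\mathcal Q]_{j_0+e}\to[\mathcal Q]_{j_1}$ is zero. The triangles $[\mathcal Q]_j\to[\mathcal K]_j\to[\mathcal O_Z]_j$ then show that $[\mathcal O_Z]_{j_0+e}\to[\mathcal O_Z]_{j_1}$ lifts to $[\mathcal K]_{j_1}$. By (G2), the inclusion in the statement is the composite
$$[\mathcal O_\Delta]_{j_0}\to[\mathcal O_Z]_{j_0+e}\to[\mathcal O_Z]_{j_1}\to[\mathcal O_\Delta]_{j_1}.\qquad∎$$

### The inverse Cartier transform

The frame bundle of $T_{Y'}(-\log D')$ turns a Higgs module $H$ into a nilpotent logarithmic Higgs bundle on $Y'$. Let $C(H)$ be its inverse Cartier transform [OV, Sc].

We use the explicit form in [LSZ, §2] and [LSYZ, Appendix]. Choose local logarithmic Frobenius lifts $\tilde F_\alpha$ modulo $p^2$. On each chart, give the Frobenius pullback of the Higgs bundle the connection $\nabla^{\mathrm{can}}+(d\tilde F_\alpha/p)(\theta)$. Glue these by $\exp h_{\alpha\beta}(\theta)$, where $h_{\alpha\beta}$ is the Deligne–Illusie cocycle.

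For modules with bounded weights, the nilpotence order of $\theta$ is bounded in terms of $n$. So, after increasing $p_0$, these formulas make sense and give the following.

- **(C1)** $C$ is an exact functor to locally free connections, compatible with $\operatorname{Hom}$. The connection $C(\omega)$ is $F^*\bigwedge^nT_{Y'}(-\log D')$ with its canonical connection.
- **(C2)** On the dense open set $U_0=U\cap\{x_1\cdots x_n\ne0\}$, the lift $x_i\mapsto x_i^p$ identifies $C(H)$ with
$$C_0(H)=\Big(\mathcal O\otimes H,\ d+\sum\theta_i\,d\log x_i\Big).$$

The formula for $C_0$ makes sense for all $\operatorname{Sym}V$-modules, and also over $W$.

Put $\mathcal E=C(E)$, with $E$ as in Proposition 4.1. It inherits a $\Lambda$-action and a grading. Let $\mathcal T_Y$ be the bounded derived category of connections on $Y$ with a horizontal $\mathcal O_Y$-linear $\Lambda$-action. Such connections are modules over the tensor product of $\Lambda$ with the sheaf of logarithmic crystalline differential operators. That sheaf has a flat lift to $W$, so the operator $o$ is defined on $\mathcal T_Y$.

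For $B\in D^b(Y')$ and $\mathcal M\in\mathcal T_Y$, put
$$\mathcal M_B=F^*B\otimes\mathcal E\in\mathcal T_Y,\qquad\Psi_j(\mathcal M)=\mathrm{DR}_j\langle\mathcal E,\mathcal M\rangle\in D(Y').$$
Here $F^*B$ carries its canonical connection, and we represent $B$ by a bounded complex of vector bundles. The projection formula gives $\Psi_j(\mathcal M_B)=B\otimes\Psi_j(\mathcal E)$.

We need two maps. By (4), $F^*\mathcal O(-D')=\mathcal O(-pD)$ is contained in $\mathcal O\{2j_0\}$. So $\mathrm{id}_{\mathcal E}$ defines
$$\eta\colon\mathcal O(-D')\to\Psi_{j_0}(\mathcal E).$$
By (G3), the Cartier operator $F_*\Omega^n_Y\to\Omega^n_{Y'}$ defines a chain map
$$\mathrm{DR}_{j_1}(C\omega)[n]\to\Omega^n_{Y'}\otimes\textstyle\bigwedge^nT_{Y'}(-\log D')=\mathcal O(-D').$$
Composing it with $\mathrm{DR}_{j_1}(C\phi)$ gives
$$\tau\colon\Psi_{j_1}(\mathcal E)[2n]\to\mathcal O(-D').$$

**Proposition 5.2.** *For every $B\in D^b(Y')$, the composite*
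$$\sigma_B\colon B(-D')\xrightarrow{\eta}\Psi_{j_0}(\mathcal M_B)\to\Psi_{j_1}(\mathcal M_B)\xrightarrow{\Psi_{j_1}(o^n)}\Psi_{j_1}(\mathcal M_B)[2n]\xrightarrow{\tau}B(-D')$$
*is an isomorphism.*

*Proof.* By (o1), $\sigma$ is a natural transformation of triangulated functors. The objects on which it is invertible therefore form a thick subcategory. Line bundles generate $D^b(Y')$, so we may assume that $B$ is a line bundle.

Then $\sigma_B$ is a global function on $Y'$, and hence constant on each component. We may compute it over an open subset of $U_0$ on which $F^*B$ is trivialized by a trivialization of $B$. There $\mathcal M_B=C_0(E)$. Since $C_0$ is defined over $W$, (o2) shows that the operator $o$ on $\mathcal M_B$ is $C_0$ applied to the operator $o$ on $E$.

For every $\operatorname{Sym}V$-module $H$ there is a natural chain map
$$\mathcal O_{Y'}\otimes\operatorname{Kos}_\theta(H)\to F_*\big(C_0(H)\otimes\Omega^\bullet\big),$$
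which sends the basis of $V^*$ to the forms $d\log x_i$. The Cartier operator sends $d\log x_1\wedge\dots\wedge d\log x_n$ to the corresponding form on $Y'$. By naturality of this chain map, $\sigma_B$ is multiplication by $\pm\phi(\epsilon)$. This is nonzero by Proposition 4.1. ∎

## 6. Proof of Theorem A

Let $\mathcal W$ be the graded algebra on degree one generators $z,x_i,\partial_i$, which commute except for the relations (3). Put $\mathcal A=\mathcal W\otimes\Lambda$, with $\Lambda$ in degree zero. Let $\mathcal T$ be the bounded derived category of all graded $\mathcal A$-modules. Čech complexes define a functor
$$\Gamma\colon\mathcal T_Y\to\mathcal T,\qquad\Gamma(\mathcal M)=\bigoplus_jR\Gamma(Y,\mathcal M\{j\}).$$
It is defined over $W$, so it commutes with $o$.

Put $J=\{j_1-n,\dots,j_1+n\}$. Call a morphism $M\to M'$ in $\mathcal T$ *negligible* if $M_j\to M'_j$ is stably zero over $L$ for every $j\in J$. Negligible morphisms form an ideal that is closed under shifts.

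For $M\in\mathcal T$, consider the sheaves
$$F_*\mathcal E^\vee\{j\}\otimes_kM_j\qquad(j\in J).$$
Form their Koszul complex on the $3n$ commuting operators $u_i,v_i,w_i$, with $u_i$ and $v_i$ given by the formulas of §5. Let $\Theta(M)\in D(Y')$ be the result of applying $\hat C$ to this complex. With the same degree convention as for $\mathrm K_{j_1}$, the Künneth formula gives
$$\Theta\Gamma(\mathcal M)=R\mathrm{pr}_{1*}\,\mathrm K_{j_1}\langle\mathrm{pr}_1^*\mathcal E,\mathrm{pr}_2^*\mathcal M\rangle .$$
Thus $\rho$ induces a natural transformation $\rho\colon\Theta\Gamma\to\Psi_{j_1}$. By Lemma 5.1, for every $A\in D^b(Y')$,
$$\Psi_{j_0}(\mathcal M_A)\to\Psi_{j_1}(\mathcal M_A)\quad\text{factors through }\rho.\tag{5}$$

**Lemma 6.1.** *The functor $\Theta$ kills every composite of $3n+1$ negligible morphisms.*

*Proof.* Filter $\Theta$ by Koszul degree. There are $3n+1$ graded pieces. Each is a finite sum of shifts of functors $M\mapsto\hat C(F_*\mathcal E^\vee\{j\}\otimes_kM_j)$ with $j\in J$. These functors kill negligible morphisms by Lemma 3.1(c). Apply Lemma 2.1(b). ∎

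**Lemma 6.2.** *For every $M\in\mathcal T$, the morphism $o\colon M\to M[2]$ is a composite of two negligible morphisms.*

*Proof.* Call an object a *cell* if it is a finite sum of objects $\mathcal A(-j)\otimes_LI[-s]$, where $I$ is a direct sum of cyclic $L$-modules. Cells have evident lifts to $W$.

Morphisms between cells also lift. By adjunction, such a morphism is a family of classes in groups $\operatorname{Ext}^i_L(L/y^a,I')$, with $I'$ a direct sum of modules $L/y^b$. Compute these groups and their analogues over $W$ by the periodic resolution of $L/y^a$. Every cocycle lifts, because the kernel of a power of $y$ on $k[y]/(y^b)$ is spanned by monomials. Hence the cone of a morphism between cells lifts to $W$.

Apply Lemma 3.1(a) to each $M_j$ with $j\in J$. By adjunction we obtain a cell $P_0$ and a triangle $P_0\to M\to M'$. For $j\in J$, the map $M_j\to M'_j$ kills the chosen map $I[-s]\to M_j$. It therefore factors through a bounded free complex. So $M\to M'$ is negligible.

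Repeating this gives a triangle $P_1\to M'\to M''$, with $P_1$ a cell and $M'\to M''$ negligible. By the octahedral axiom, the fibre $P$ of $M\to M''$ is the cone of a map $P_1[-1]\to P_0$. Thus $P$ lifts, and $o$ vanishes on $P$ by (o3).

By naturality, the composite $P\to M\xrightarrow{o}M[2]$ is zero. Hence $o$ factors through $M\to M'\to M''$. ∎

**Lemma 6.3.** *There is an object $G\in D^b(Y')$ such that $\Gamma(\mathcal M_f)$ is negligible for every $G$-ghost $f$.*

*Proof.* Put $\mathcal G_j=F_*\mathcal E\{j\}$. This is a vector bundle on $Y'$ with an $L$-action. The projection formula gives
$$H^0\hat C_a\big(\Gamma(\mathcal M_B)_j\big)=H^0\big(Y',B\otimes\hat C_a(\mathcal G_j)\big).$$

By Proposition 4.1(i), $\mathcal G_j$ is a finite direct sum $\bigoplus_t\mathcal G_{j,t}$ in which $y$ raises $t$ by one. So $\hat C_a(\mathcal G_j)$ is the direct sum over $t\in\mathbb Z$ of the bounded complexes of vector bundles
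$$G_{j,a,t}=\big(\cdots\to\mathcal G_{j,t}\xrightarrow{y^a}\mathcal G_{j,t+a}\xrightarrow{y^{p-a}}\mathcal G_{j,t+p}\to\cdots\big),$$
with $\mathcal G_{j,t}$ in degree zero. We have $G_{j,a,t+p}=G_{j,a,t}[2]$. Put
$$G=\bigoplus_{j\in J}\ \bigoplus_{a=1}^{p-1}\ \bigoplus_{t=0}^{p-1}G_{j,a,t}^\vee .$$
A $G$-ghost then induces zero on all the cohomology groups displayed above. Apply Lemma 3.1(b). ∎

*Conclusion of the proof.* Let $f\colon A\to B$ be a composite of $n+1$ $G$-ghosts in $D^b(Y')$. Put
$$\alpha=o^n\circ\mathcal M_f\colon\mathcal M_A\to\mathcal M_B[2n].$$
By Lemmas 6.2 and 6.3, $\Gamma(\alpha)$ is a composite of $2n+(n+1)=3n+1$ negligible morphisms. So $\Theta\Gamma(\alpha)=0$ by Lemma 6.1.

By (5) and the naturality of $\rho$, the composite
$$\Psi_{j_0}(\mathcal M_A)\to\Psi_{j_1}(\mathcal M_A)\xrightarrow{\Psi_{j_1}(\alpha)}\Psi_{j_1}(\mathcal M_B)[2n]$$
is zero. Composing with $\eta$ and $\tau$ gives $\sigma_B\circ f(-D')=0$. By Proposition 5.2, $f=0$.

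The schemes $Y'$ and $Y$ are isomorphic, since $k$ is perfect. So on every geometric fibre of characteristic $p>p_0$ there is an object $G$ such that all composites of $n+1$ $G$-ghosts vanish.

Finally let $s\in S(K)$, with $K$ any field of characteristic $p>p_0$, and take $k=\bar K$. The object $G$ is defined over a finite extension $K'/K$. Let $G_0$ be its pushforward to $Y_s$. The right adjoint of this pushforward is isomorphic to base change, so a $G_0$-ghost becomes a $G$-ghost over $\bar K$. A composite of $n+1$ $G_0$-ghosts therefore vanishes over $\bar K$, and hence over $K$.

By Lemma 2.1(a), $\operatorname{Rdim}Y_s\le n$, and so $\operatorname{Rdim}\mathcal X_s\le n$. Rouquier's lower bound completes the proof of Theorem A. ∎
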